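\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\lr}{\langle\cdot,\cdot\rangle}
\newcommand{\tM}{\widetilde M}
\newcommand{\tW}{\widetilde W}
\newcommand{\hC}{\widehat{\mathcal C}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[A Fox--Milnor condition for knots of finite order]{A Fox--Milnor condition for knots of finite concordance order}
\author{Claude}
\date{Autonomous unpublished manuscript}

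\begin{abstract}
The Alexander polynomial of a slice knot factors as $f(t)f(t^{-1})$. We prove a counterpart for knots of finite order in the topological concordance group: for some power of two $k$, the polynomial $\Delta_K(t^k)$ factors as $g(t)\bar g(t^{-1})$ over the $k$-th cyclotomic field. More precisely, for every symmetric irreducible polynomial outside an explicit exceptional class, we lift the mod $2$ invariant of Fox and Milnor to an integer valued concordance homomorphism. It follows that infinitely many algebraic concordance classes of order two consist entirely of knots of infinite order. Among quadratic polynomials, and among quartic ones with a real root, the exceptional polynomials are exactly those of negative amphichiral knots. The proof combines Casson--Gordon invariants with a rigidity argument for commuting automorphisms of a solenoid.
\end{abstract}

\maketitle

\section{Introduction}

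\subsection{Preliminaries}
Let $\mathcal C$ be the topological (locally flat) concordance group of knots in $S^3$. Levine \cite{levine1,levine2} constructed a surjection from $\mathcal C$ onto the algebraic concordance group\footnote{We write $\Z/m$ for cyclic groups and reserve $\Z_p$ and $\Q_p$ for the $p$-adic integers and numbers.}
$$\mathcal C_1\cong \Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty .$$
The signatures of a knot decide whether its image has infinite order. Once they vanish, the remaining algebraic invariants are torsion. This includes the rational Witt classes computed by Jabuka \cite{jabuka}. By themselves these invariants only bound the order of a knot from below, by two or by four.

All known torsion in $\mathcal C$ comes from negative amphichiral knots, and Gordon asked whether every class of order two contains such a knot (see \cite{kirby,survey}). By work of Hartley and Kawauchi \cite{hk} and Hartley \cite{hartley}, the Alexander polynomial of a negative amphichiral knot satisfies
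\begin{equation}\label{HK}
\Delta(t^2)=f(t-t^{-1})\,f(t^{-1}-t)\qquad\mbox{for some } f\in\Z[z] \mbox{ with } f(0)=1 .
\end{equation}
So if all torsion has this origin, the polynomials of torsion knots must obey an arithmetic restriction much stronger than having algebraic order at most two. In this article we prove such a restriction unconditionally.

The closest earlier results are due to Livingston and Naik \cite{ln1,ln2}. They showed that a knot has infinite order if, for a prime $p\equiv 3\pmod 4$, the $p$-primary homology of its double branched cover is cyclic of order an odd power of $p$. Some non-cyclic groups are treated in \cite{ln3}. Such knots never have algebraic order two. In algebraic order two, infinite order has been established for particular knots and families, topologically in \cite{tamulis,collins} and smoothly in \cite{lisca,gj} among others, by computing finer invariants of the knots in question. We know of no earlier criterion in this case which uses only the Alexander polynomial or the Seifert form.

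\subsection{Statement of results}
We normalize Alexander polynomials by $\Delta_K(t)=\Delta_K(t^{-1})$ and $\Delta_K(1)=1$. A {\em symmetric prime} is an irreducible $\delta\in\Z[t^{\pm1}]$ with the same two properties. We write $e_\delta(K)$ for the exponent of $\delta$ in $\Delta_K$. The theorem of Fox and Milnor \cite{fm} says that $e_\delta$ mod $2$ is a homomorphism $\mathcal C\to\Z/2$. If $\alpha$ is a root of $\delta$, then $\Q(\alpha)$ has an involution $w\mapsto\bar w$ determined by $\bar\alpha=\alpha^{-1}$. The degree of $\delta$ is the degree of this field.

\begin{definition}
A symmetric prime $\delta$ is exceptional if there are $w\in\Q(\alpha)$ and integers $a\ge1$ and $b$ with
\begin{equation}\label{exc}
w\bar w=-1\qquad\mbox{and}\qquad w^a=\alpha^b .
\end{equation}
\end{definition}

\begin{theorem}\label{main1}
For every symmetric prime $\delta$ which is not exceptional, there is a homomorphism $\sigma_\delta:\mathcal C\to\Z$ such that, for all knots $K$,
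$$\sigma_\delta(K)\equiv e_\delta(K)\pmod 2\qquad\mbox{and}\qquad|\sigma_\delta(K)|\le e_\delta(K).$$
\end{theorem}

\begin{theorem}\label{main2}
If $K$ has finite order in $\mathcal C$, then every symmetric prime with odd exponent in $\Delta_K$ is exceptional. Consequently there are a power of two $k$ and a polynomial $g\in\Q(e^{2\pi i/k})[t^{\pm1}]$ with
$$\Delta_K(t^k)=g(t)\,\bar g(t^{-1}),$$
where $\bar g$ is obtained by complex conjugation of the coefficients.
\end{theorem}

Both theorems carry over at once to the smooth concordance group. We prove them for the group $\hC$ of knots in integral homology spheres modulo locally flat concordance in homology cobordisms, to which $\mathcal C$ maps.

\begin{remark}\label{order2}
When $\delta$ has a root on the unit circle, Milnor's signature \cite{milnor} serves as $\sigma_\delta$. Theorem \ref{main1} provides a substitute when there is no such root. These new homomorphisms depend on choices of signs and are not canonical.

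If $\Delta_K=\delta$, the isometric structure of $K$ is a Hermitian form of rank one over $\Q(\alpha)$. Thus the first equation in \eqref{exc} is solvable exactly when $K$ has order two in $\mathcal C_1$. The point of our theorems is the second equation.
\end{remark}

Exceptional polynomials are very special, as the next result shows.

\begin{theorem}\label{test}
Let $\delta$ be exceptional. Then $\delta$ has no root on the unit circle, and $\delta(t^2)$ is reducible over $\Q(i)$. If $i\notin\Q(\alpha)$, for instance if $\delta$ has a real root, then $\alpha=\pm s^k$ for some power of two $k\ge2$ and some $s\in\Q(\alpha)$ with $s\bar s=-1$. In this case the leading coefficient of $\delta$ is a square up to sign.
\end{theorem}

In two broad cases our condition is best possible.

\begin{theorem}\label{sharp}
Consider the following properties of a symmetric prime $\delta$.
\begin{enumerate}
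\item[(i)] $\delta$ is exceptional.
\item[(ii)] $e_\delta(K)$ is odd for some knot $K$ of finite concordance order.
\item[(iii)] $\delta$ is the Alexander polynomial of a negative amphichiral knot.
\end{enumerate}
If $\delta$ has degree at most four and $i\notin\Q(\alpha)$, they are equivalent for knots in $S^3$. If $\delta$ is of any degree and has a positive real root, they are equivalent for knots in homology spheres, with orders taken in $\hC$.
\end{theorem}

\subsection{Applications and examples}
Put $\delta_n=-nt+(2n+1)-nt^{-1}$. The details of the following examples are in section \ref{computations}.

\begin{example}\label{ex1}
The knot $8_1$ has Alexander polynomial $\delta_3$ and algebraic order two. Every knot algebraically concordant to it has infinite order in $\mathcal C$. Moreover, $\mathcal C_1$ has a subgroup $(\Z/2)^\infty$ in which no nonzero element is represented by a knot of finite order.
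\end{example}

\begin{example}\label{ex2}
The pretzel knots $P(-3,9,15,-5,-5)$ and $P(-3,-5,-11,15,15)$ have signature zero and square determinant, and were shown not to be slice in \cite{jabuka}. Both have algebraic order two and infinite order in $\mathcal C$. The order remains infinite after inserting any number of pairs of odd parameters $p,-p$ and permuting the parameters arbitrarily.
\end{example}

Our results do not settle Gordon's question, and they say nothing about algebraically slice knots. There is also a gap between \eqref{HK} and \eqref{exc}, which another knot from \cite{jabuka} illustrates.

\begin{example}\label{ex3}
The Alexander polynomial of $P(5,-3,8)$ is exceptional but does not satisfy \eqref{HK}. We do not know whether a knot of finite order can have this polynomial.
\end{example}

We close with two general consequences.

\begin{corollary}\label{quadratic}
There is a knot of finite order in $\mathcal C$ with Alexander polynomial $\delta_n$ if and only if $n=m^2$ or $n=m(m+1)$ for an integer $m$.
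\end{corollary}

By comparison, a knot with polynomial $\delta_n$ has algebraic order at most two whenever $4n+1$ is a sum of two squares \cite{levine2}. The number of such $n$ up to $N$ grows like $N/\sqrt{\log N}$, while only about $2\sqrt N$ of them survive corollary \ref{quadratic}.

\begin{corollary}\label{summand}
Any family of knots whose Alexander polynomials are distinct non-exceptional symmetric primes is a basis of a free Abelian direct summand of $\mathcal C$.
\end{corollary}

\subsection{Organization}
Section \ref{background} reviews isometric structures and $\rho$-invariants. In section \ref{functions} we equip the isometric structure of a knot with a sequence of real functions, a variant of the invariants of Casson and Gordon \cite{cg}. We show that their averages can vanish only on isotropic subspaces. As in \cite{ln1}, this starts from the relation between Casson--Gordon invariants and self-linking numbers. In section \ref{structures} we break the resulting objects into prime pieces and show that the pieces of a slice knot cancel in pairs. A prime piece can therefore have finite order only if it is isomorphic to its negative. Section \ref{automorphisms} shows that the eigenvalues of such an isomorphism are roots of powers of those of the covering translation, which proves theorem \ref{main1}. Section \ref{computations} contains the proof of theorem \ref{test} and the examples. The remaining proofs are in section \ref{last}.

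\section{Isometric structures and $\rho$-invariants}\label{background}

\subsection{The Milnor form}\label{milnorform}
All manifolds are oriented, and $4$-manifolds are topological. We use normal bundles, transversality and stable smoothing for them as provided by \cite{fq}.

Throughout, $M$ denotes a finite disjoint union of zero surgeries $M_K$ on knots in homology spheres. It comes with a map to $S^1$ of degree one on each meridian, and with a regular fiber $\Sigma$ of that map. Let $M_n$ and $\tM$ be the induced $n$-fold and infinite cyclic covers, and let $t$ be the covering translation. We fix a lift of $\Sigma$ and let $M_{[n]}\subset\tM$ be the compact piece between $\Sigma$ and $t^n\Sigma$. The same notation applies to $4$-manifolds over $S^1$. Put
$$H=H(M)=H^1(\tM;\Q),\qquad\langle x,y\rangle=(x\cup y)[\Sigma].$$
The characteristic polynomial of $t$ on $H$ is, up to units, the product of the Alexander polynomials of the knots. Milnor's duality theorem \cite{milnor}, a consequence of Poincar\'e duality over $\Q[t^{\pm1}]$, gives two facts. First, $\lr$ is a non-degenerate skew form with isometry $t$. Second, if $M=\partial W$ over $S^1$ and $H_*(\tW;\Q)$ is finite dimensional, then the image of $H^1(\tW;\Q)$ in $H$ is an invariant Lagrangian. Here and below, \lq\lq invariant\rq\rq\ means $t$-invariant.

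\begin{lemma}\label{cobordism}
If $K_1\#\cdots\#K_r$ is trivial in $\hC$, then $M=\bigsqcup M_{K_j}$ bounds a compact $4$-manifold $W$ over $S^1$ such that $H_*(\tW;\F)$ is finite dimensional for every field $\F$.
\end{lemma}
\begin{proof}
Gluing $M_K\times I$ to $M_J\times I$ along the surgery solid tori in their top ends gives a cobordism from $M_K\sqcup M_J$ to $M_{K\#J}$. It is homotopy equivalent to the union of $M_K$ and $M_J$ along a meridian. Iterate this, and close up with the exterior of a slice disk in a homology ball. The infinite cyclic cover of a compact homology circle has finite dimensional homology over any field \cite{milnor}. This applies to the exteriors of the knots and of the disk, and the Mayer--Vietoris sequence finishes the proof.
\end{proof}

The Mayer--Vietoris sequence of $M_{[n]}$ and its complement in $\tM$, and likewise for $W$, shows that for every prime $p$
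\begin{equation}\label{bounded}
\sup_n\,\dim H_*(M_{[n]};\F_p)<\infty,\qquad\sup_n\,\dim H_*(W_{[n]};\F_p)<\infty .
\end{equation}

For a symmetric prime $\delta$, let $H_\delta\subset H$ be the subspace annihilated by a power of $\delta(t)$. It is an orthogonal summand, and an invariant Lagrangian of $H$ meets it in a Lagrangian.

Suppose that $\delta$ has a root $\alpha$ on the unit circle. The generalized $\alpha$-eigenspace of $H(M_K)\otimes\C$ has dimension $e_\delta(K)$ and carries the non-degenerate Hermitian form $i\langle x,\bar y\rangle$. By lemma \ref{cobordism} its signature is a concordance homomorphism, which proves theorem \ref{main1} for such $\delta$. {\em From here to the end of section \ref{automorphisms} we fix a symmetric prime $\delta$ with no root on the unit circle.}

\subsection{The $\rho$-invariant}
A {\em character} of a space $Y$ is a class $\chi\in H^1(Y;U(1))$, or equivalently a flat unitary line bundle. Let $b(Y,\chi)$ be the total dimension of the twisted homology $H_*(Y;\chi)$. If $Y$ is a compact manifold and $\chi$ has order a power of the prime $p$, then
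\begin{equation}\label{modp}
b(Y,\chi)\le\dim H_*(Y;\F_p).
\end{equation}
Indeed, the twisted boundary matrices have entries in a ring $\Z[\zeta]$ with $\zeta$ of order a power of $p$, and their ranks can only drop under the map $\Z[\zeta]\to\F_p$ sending $\zeta$ to $1$.

For a closed $3$-manifold $Y$, let $\rho(Y,\chi)\in\R$ be the invariant of Atiyah, Patodi and Singer \cite{aps}. It is the difference of the twisted and untwisted $\eta$-invariants of the odd signature operator. We need four standard properties. In them $\epsilon\in H^1(Y;\Z)$, $\omega\in U(1)$ and $\zeta_m=e^{2\pi i/m}$.

\begin{enumerate}
\item[(R1)] If $(Y,\chi)=\partial(W,\chi)$, then $\rho(Y,\chi)=\sign W-\sign(W,\chi)$.
\item[(R2)] The function $b(Y,\cdot)$ is upper semicontinuous, $\rho(Y,\cdot)$ is continuous on each level set of $b(Y,\cdot)$, and
$$\limsup_{\chi'\to\chi}|\rho(Y,\chi')-\rho(Y,\chi)|\le b(Y,\chi).$$
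In particular $\rho(Y,\cdot)$ is a bounded Borel function on the compact group $H^1(Y;U(1))$.
\item[(R3)] If $Y'\to Y$ is the $\ell$-fold cyclic cover defined by $\epsilon$, then
$$\rho(Y',\chi)=\sum_{\omega^\ell=1}\big(\rho(Y,\chi\omega^\epsilon)-\rho(Y,\omega^\epsilon)\big).$$
\item[(R4)] For $\xi\in H^1(Y;\Z/m)$ put $c(\xi)=(\xi\cup\beta\xi)[Y]\in\Z/m$, where $\beta$ is the Bockstein. Then, with a universal sign,
$$\rho(Y,\zeta_m^{\xi}\omega^\epsilon)\equiv\pm\,2c(\xi)/m\pmod\Z .$$
\end{enumerate}

Property (R1) is \cite[II, Theorem 2.4]{aps}. It holds for topological $W$ because $W$ becomes smoothable after connected sum with closed simply connected manifolds, which changes both signatures equally. For (R2), the $\eta$-invariant varies continuously apart from the signs of eigenvalues that move away from zero, and the kernel of the operator is $H^0\oplus H^2$; see \cite[III, \S2]{aps} and \cite{levine3}. Property (R3) follows by splitting the forms on $Y'$ into eigenspaces of the covering group. Finally, by (R1) both sides of (R4) are homomorphisms on the bordism group $\Omega_3(\Z/m\times\Z)\cong\Z/m$. This group is generated by the lens space $L(m,1)$ with $\epsilon=0$ and its standard class $\xi$, for which $c(\xi)=\pm1$ and $\rho=\pm(1-2(m-1)/m)$.

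The next lemma is a crude form of Wall's non-additivity theorem \cite{wall}.

\begin{lemma}\label{replace}
Let $F$ and $F'$ be compact $3$-manifolds with the same boundary. There is a constant $C$, depending only on $F$ and $F'$, such that
$$|\rho(E\cup F,\chi)-\rho(E\cup F',\chi')|\le C$$
for every compact $E$ with $\partial E=-\partial F$ and all characters $\chi,\chi'$ which agree on $E$.
\end{lemma}
\begin{proof}
Attach $E\times I$, $F\times I$ and $F'\times I$ to $\partial F\times D^2$ along three disjoint arcs of $\partial D^2$. The resulting manifold $W$ has boundary
$$(E\cup F)\sqcup-(E\cup F')\sqcup(F'\cup-F).$$
It retracts to the union of $E$, $F$ and $F'$ along $\partial F$, so the two flat bundles extend to a flat bundle on $W$. The second homology of the three pieces comes from $\partial W$ and hence lies in the radical of the intersection form. By Mayer--Vietoris it spans a subspace of codimension at most $2\dim H_1(\partial F;\chi)$. So the twisted signature of $W$, and likewise the untwisted one, is bounded in terms of $\partial F$. Now apply (R1), and use (R2) to bound $\rho$ on the fixed manifold $F'\cup-F$.
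\end{proof}

\section{The signature functions}\label{functions}

\subsection{Construction}
For a finite dimensional rational vector space $V$ with dual $V^\vee$, put
$$V_p=V\otimes\Q_p=\mathrm{Hom}(V^\vee,\Q_p),\qquad\T(V)=\mathrm{Hom}(V^\vee,U(1)).$$
The solenoid $\T(V)$ is the compact metrizable group dual to the discrete group $V^\vee$. The functor $\T$ is exact. Through $\Q_p\to\Q_p/\Z_p\subset\R/\Z\cong U(1)$ we view elements of $V_p$ as points of $\T(V)$. They form a dense subgroup, since no nonzero element of $V^\vee$ is killed by all of them.

Let $\iota\in H^1(\tM;H^\vee)$ be the tautological class, where $H^\vee=H_1(\tM;\Q)$. We would like to close up $(M_{[n]},\iota)$ with a fixed cap, but $(\Sigma,\iota)$ need not bound. However, multiplication by $2$ on $H^\vee$ acts as multiplication by $4$ on $\Omega_2(H^\vee)=\Lambda^2H^\vee$. Hence there are a compact $3$-manifold $F$ and a class $\phi\in H^1(F;H^\vee)$ with
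$$\partial(F,\phi)=(\Sigma,2\iota)\sqcup4(-\Sigma,\iota).$$
Cap the two ends of $(M_{[n]},2\iota)\sqcup4(-M_{[n]},\iota)$ with $(F,\phi)$ and $(-F,t^n\phi)$. This gives a closed manifold $Y_n$, and we choose a class $\phi_n\in H^1(Y_n;H^\vee)$ extending the classes on the pieces. For $\chi\in\T(H)$ define
$$S_n(\chi)=\rho(Y_n,\chi\phi_n),\qquad N_n(\chi)=b(Y_n,\chi\phi_n).$$
We make all choices one component of $M$ at a time. Then $S_n$ is additive under disjoint union and changes sign with the orientation. It vanishes at the trivial character.

\begin{lemma}\label{basic}
The following hold, with $O(1)$ depending only on $M$, $\Sigma$ and $F$.
\begin{enumerate}
\item[(a)] $S_{n+n'}(\chi)=S_n(\chi)+S_{n'}(t^n\chi)+O(1)$, and likewise for $N$.
\item[(b)] Up to $O(1)$, the number $S_n(\chi)$ depends only on the character $\chi\iota$ of $\tM$. If $\chi\iota$ is pulled back from a character $\chi'$ of $M_n$, then
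$$S_n(\chi)=\rho(M_n,\chi'^{\,2})-4\rho(M_n,\chi')+O(1).$$
\item[(c)] For each prime $p$, the numbers $N_n(x)$ are bounded independently of $n$ and of $x\in H_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
One passes from $Y_n\sqcup Y_{n'}$ to $Y_{n+n'}$, and from $Y_n$ to $M_n\sqcup4(-M_n)$, by replacing $F\sqcup-F$ with $\partial F\times I$. Changing $\chi$ while keeping $\chi\iota$ fixed alters the character only on the caps. So all statements about $S$ follow from lemma \ref{replace}. Part (a) for $N$ follows from the Mayer--Vietoris sequence. Part (c) follows from that sequence together with \eqref{bounded} and \eqref{modp}.
\end{proof}

\begin{proposition}\label{slice}
Suppose that $K_1\#\cdots\#K_r$ is trivial in $\hC$ and let $M=\bigsqcup M_{K_j}$. Then $H_\delta$ has an invariant Lagrangian $P$ such that, for each prime $p$, the numbers $S_n(x)$ are bounded independently of $n$ and of $x\in P_p$.
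\end{proposition}
\begin{proof}
Take $W$ from lemma \ref{cobordism} and let $P$ be the intersection of $H_\delta$ with the image of $H^1(\tW;\Q)$. For $x\in P_p$, the corresponding character of $\tM$ extends to a character $\chi$ of $\tW$ with values in $\Q_p/\Z_p$. On the compact piece $W_{[n]}$ its order is a power of $p$. Replacing the caps of $Y_n$ by copies of a fiber of $W\to S^1$, lemma \ref{replace} gives
$$S_n(x)=\rho(\partial W_{[n]},\chi^2)-4\rho(\partial W_{[n]},\chi)+O(1).$$
The right side is bounded by (R1), \eqref{bounded} and \eqref{modp}.
\end{proof}

\subsection{Averages}
By a {\em measure} we mean a $t$-invariant Borel probability measure. For a measure $\mu$ on $\T(H)$, lemma \ref{basic}(a) shows that the limits
$$\bar S(\mu)=\lim_{n\to\infty}\frac1n\int S_n\,d\mu,\qquad\bar N(\mu)=\lim_{n\to\infty}\frac1n\int N_n\,d\mu$$
exist, and that the $n$-th terms differ from them by at most $C/n$ with $C$ independent of $\mu$. For Haar measures these are analogues of the $L^2$-invariants of Cochran, Orr and Teichner \cite{cot}.

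Call a prime $p$ {\em good} if it is odd and divides none of the leading coefficients of the Alexander polynomials involved in $M$. Then $H_1(\tM;\Z_{(p)})$ is finitely generated over $\Z_{(p)}$, so
$$\mathcal L=H^1(\tM;\Z_p)$$
is a lattice in $H_p$ with $t\mathcal L=\mathcal L$.

\begin{lemma}\label{averages}
Let $U\subset H$ be an invariant subspace.
\begin{enumerate}
\item[(a)] If $\mu_j\to\mu$ weakly and $\bar N(\mu)=0$, then $\bar N(\mu_j)\to0$ and $\bar S(\mu_j)\to\bar S(\mu)$.
\item[(b)] The Haar measure $\nu$ of $\T(U)$ has $\bar N(\nu)=0$.
\item[(c)] If $p$ is good and $x\in U_p$, there is a measure $\mu_x$ on $\T(U)$ with $\bar N(\mu_x)=0$ and $\bar S(\mu_x)=\lim_nS_n(x)/n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By (R2), $N_n$ is upper semicontinuous, and the upper semicontinuous envelope of $\pm S_n$ is at most $\pm S_n+N_n$. Therefore
$$\limsup_j\int N_n\,d\mu_j\le\int N_n\,d\mu,\qquad\limsup_j\Big|\int S_n\,d\mu_j-\int S_n\,d\mu\Big|\le\int N_n\,d\mu .$$
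Divide by $n$ and let $n\to\infty$, using the uniform estimate $C/n$.

(b) A minor of a twisted boundary matrix of $Y_n$ is a trigonometric polynomial on a finite dimensional quotient torus of $\T(U)$. If it is nonzero at the trivial character, it is nonzero almost everywhere. Thus $N_n$ is almost everywhere at most its value at the trivial character, which is bounded by lemma \ref{basic}(c).

(c) The coset $x+(\mathcal L\cap U_p)$ has a finite orbit under $t$. Let $\mu_x$ be the average of the Haar measures of the cosets in this orbit. It is carried by $U_p$, so $\bar N(\mu_x)=0$ by lemma \ref{basic}(c). For $y\in t^jx+\mathcal L$, lemma \ref{basic}(b) gives $S_n(y)=S_n(t^jx)+O(1)$. Expanding $S_{n+j}(x)$ in two ways by lemma \ref{basic}(a) shows that $S_n(t^jx)-S_n(x)$ is bounded for fixed $j$. The claim follows.
\end{proof}

\subsection{Vanishing forces isotropy}

\begin{proposition}\label{isotropic}
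Let $U\subset H_\delta$ be an invariant subspace and $p$ a good prime. If $S_n(x)/n\to0$ for every $x\in U_p$, then $\lr$ vanishes on $U$.
\end{proposition}
\begin{proof}
Suppose that $\lr$ does not vanish on $U$. Choose $n_0\ge1$ with $t^{n_0}\equiv1\pmod p$ on $\mathcal L$, and let $T$ be the $p$-adic logarithm of $t^{n_0}$. It preserves $\mathcal L$ and $U_p$, and it is skew-adjoint since $t$ is an isometry. It is invertible on $U_p$ since no root of $\delta$ is a root of unity. So $\langle x,Ty\rangle$ is a nonzero symmetric form on $U_p$, and we may fix $x\in\mathcal L\cap U_p$ with $\langle x,Tx\rangle\ne0$.

\vskip1mm
{\em Step 1: A self-linking number.} Let $m$ be a power of $p$, and put $n=n_0m$ and $Y=M_n$. Since $t^n=\exp(mT)$, we have
$$t^nx-x=my\qquad\mbox{with } y\in\mathcal L\mbox{ and } y\equiv Tx\pmod m .$$
Consider the exact sequence of cellular cochains
$$0\to C^*(Y)\to C^*(\tM)\xrightarrow{\,t^n-1\,}C^*(\tM)\to0$$
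and its connecting homomorphism $\partial$. Taking coefficients in $\Z/m$, we see that $x$ mod $m$ is pulled back from a class $\xi\in H^1(Y;\Z/m)$.

Lift a cocycle for $\xi$ to a cochain in $C^1(Y;\Z_p)$. Its pullback has the form $\tilde x-me$, where $\tilde x$ is a cocycle representing $x$. Then $(t^n-1)e$ represents $y$, and $-de$ is the pullback of a cocycle representing $\beta\xi$. Hence $\beta\xi=-\partial y$ mod $m$. The map $\partial$ is $H^*(Y)$-linear up to sign, and $(\partial v)[Y]=\pm v[\Sigma]$ for $v\in H^2(\tM)$. Therefore
\begin{equation}\label{selflinking}
c:=c(\xi)\equiv\pm\langle x,y\rangle\equiv\pm\langle x,Tx\rangle\pmod m .
\end{equation}
In particular, the order of $c$ in $\Z/m$ tends to infinity with $m$.

\vskip1mm
{\em Step 2: Some step functions.} Let $\epsilon\in H^1(Y;\Z)$ be the class of the cover $\tM\to Y$. For $a\in\Z/m$ put $\chi_a=\zeta_m^{a\xi}$ and
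$$\psi_a(\omega)=\rho(Y,\chi_a\omega^\epsilon)-\rho(Y,\omega^\epsilon),\qquad\omega\in U(1).$$
Let $E_a$ be the set of $z\in\C^*$ for which $H_*(Y;\chi_az^\epsilon)$ or $H_*(Y;z^\epsilon)$ is nonzero.

The space $\tM$ is an increasing union of translates of the pieces $M_{[j]}$. So \eqref{bounded} and \eqref{modp} give a constant $d$, independent of $m$ and $a$, with $\dim H_*(\tM;\chi_a)\le d$. By the Wang sequence, $H_*(Y;\chi_az^\epsilon)$ is built from the kernel and cokernel of $t^n-z^{\pm1}$ on $H_*(\tM;\chi_a)$. Thus it has dimension at most $2d$, and $E_a$ has at most $2d$ elements.

By (R4), all values of $\psi_a$ lie in the single coset $\pm2a^2c/m+\Z$. By (R2), $\psi_a$ is therefore locally constant away from $E_a$, and its jumps are integers of absolute value at most $8d$.

\vskip1mm
{\em Step 3: Their means vanish.} Let $I_a$ be the mean of $\psi_a$ over $U(1)$. By (R3), $\rho(M_{n\ell},\chi_a)/\ell\to I_a$ as $\ell\to\infty$. The character $\chi_a$ pulls back to the character of $\tM$ given by $ax/m\in U_p$. So our hypothesis and lemma \ref{basic}(b) give $I_{2a}=4I_a$ for all $a$. Choosing $j\ge1$ with $2^j\equiv1\pmod m$, we get $I_a=4^jI_a$ and so $I_a=0$.

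\vskip1mm
{\em Step 4: Galois conjugation.} If $\psi_a$ jumps by $e_z$ at $z=e^{2\pi i\theta_z}$, then
$$I_a\equiv\pm2a^2c/m-\sum_ze_z\theta_z\pmod\Z .$$
Hence $\zeta_m^{2a^2c}$ is a product of powers of the elements of $E_a$, with exponents of absolute value at most $8d$.

Let $a$ be prime to $p$, and choose a field automorphism of $\C$ taking $\zeta_m^a$ to $\zeta_m$. It preserves ranks of matrices, so it takes $E_a$ to $E_1$. It takes $\zeta_m^{2a^2c}$ to $\zeta_m^{2ac}$. So each of the numbers $\zeta_m^{2ac}$, with $a$ prime to $p$, is a product of powers of the elements of $E_1$ with the same bound on the exponents. There are at most $(16d+1)^{2d}$ such products. For large $m$ this contradicts \eqref{selflinking}.
\end{proof}

\section{Signature structures}\label{structures}

We now work with families of functions $S_n:V_p\to\R$, one for each $n\ge1$ and each prime $p$. We drop the index $n$ and write $\approx$ between two expressions if, for every sufficiently large prime $p$, their difference is bounded independently of $n$ and of the vectors involved. The bound may depend on $p$.

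\begin{definition}\label{structure}
A signature structure $X=(V,\lr,t,S)$ consists of a non-degenerate skew form on a finite dimensional rational vector space $V$, an isometry $t$, and a family $S$ as above, subject to the following condition. For some $M$, with signature functions $S^M$, there are an invariant subspace $U\subset H_\delta(M)$ and a $t$-equivariant linear surjection $q:U\to V$ which preserves the forms and satisfies $S(qx)\approx S^M(x)$ for $x\in U_p$.
\end{definition}

An {\em isomorphism} is a $t$-equivariant isometry $u$ with $S(ux)\approx S(x)$. Signature structures are closed under direct sums, where the functions are added. They are also closed under $X\mapsto-X$, which negates both $\lr$ and $S$. Put $e(X)=\dim V/\deg\delta$. A knot $K$, together with the choices made in section \ref{functions}, gives a structure $X(K)$ on $H_\delta(M_K)$ with $e(X(K))=e_\delta(K)$.

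An invariant subspace $P\subset V$ is {\em null} if $S(x)\approx0$ for $x\in P_p$. We call $X$ {\em metabolic} if it has a null Lagrangian. Proposition \ref{isotropic}, applied to $q^{-1}(P)$, shows that {\em every null subspace is isotropic}.

There are two ways to simplify a structure.
\begin{itemize}
\item {\em Reduction.} Let $L\ne0$ be an invariant isotropic subspace with $S(x+y)\approx S(x)$ for $x\in L_p^\perp$ and $y\in L_p$. Then $L^\perp/L$ is a signature structure, with $S$ defined by any choice of representatives.
\item {\em Splitting.} Let $V=V'\oplus V''$ be an orthogonal sum of nonzero invariant subspaces with $S(x'+x'')\approx S(x')+S(x'')$ for $x'\in V'_p$ and $x''\in V''_p$. Then $X$ is the direct sum of structures on $V'$ and $V''$.
\end{itemize}
A reduction of a metabolic structure is metabolic: if $P$ is a null Lagrangian, so is the image of $P\cap L^\perp$ in $L^\perp/L$. We call a nonzero structure {\em prime} if it admits neither a reduction nor a splitting. By induction on dimension, these operations turn any structure into a finite, possibly empty, direct sum of primes.

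The proof of the next proposition uses the method of finite differences known from the Darmois--Skitovich theorem \cite{klr}.

\begin{proposition}\label{pairs}
If $X_1,\dots,X_r$ are prime and $X_1\oplus\cdots\oplus X_r$ is metabolic, then the indices can be divided into pairs $\{i,j\}$ with $X_j\cong-X_i$.
\end{proposition}
\begin{proof}
Let $P\subset\bigoplus V_i$ be a null Lagrangian and let $\pi_i$ be the projection to $V_i$. Thus
\begin{equation}\label{relation}
\sum_kS(\pi_kz)\approx0\qquad\mbox{for }z\in P_p .
\end{equation}
Fix $i$ and put $L=P\cap V_i$. As $P$ is Lagrangian, $\pi_i(P)=L^\perp$ in $V_i$. Comparing \eqref{relation} at $z$ and $z+y$ gives $S(x+y)\approx S(x)$ for $x\in L_p^\perp$ and $y\in L_p$. Since $X_i$ has no reduction, $P\cap V_i=0$ and $\pi_i(P)=V_i$. In particular $r\ge2$.

For $j\ne i$ put $V_{ij}=\pi_i(P\cap(V_i\oplus V_j))$. The space $P\cap(V_i\oplus V_j)$ is the graph of an equivariant bijection $u_{ij}:V_{ij}\to V_{ji}$ which negates the form and satisfies $S(u_{ij}x)\approx-S(x)$. Since $P$ is isotropic, $V_{ij}\perp V_{ik}$ for $j\ne k$. Moreover $(P\cap\ker\pi_j)^\perp=P+V_j$, which gives
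$$\pi_i(P\cap\ker\pi_j)=V_{ij}^\perp\qquad\mbox{in }V_i .$$

We claim that $R=\bigcap_{j\ne i}V_{ij}^\perp$ is zero. Given $y\in R_p$, choose for each $j\ne i$ a vector $z_j\in P_p$ with $\pi_iz_j=y$ and $\pi_jz_j=0$. Take successive differences of \eqref{relation} in the directions $z_j$. This kills every term but the $i$-th and leaves
$$\sum_{l=0}^{r-1}(-1)^l\binom{r-1}{l}S(x+ly)\approx0\qquad\mbox{for }x\in(V_i)_p,\ y\in R_p .$$
For large $p$ each $S_n$ is a bounded function, so we may average over $y$ with a translation invariant mean on the Abelian group $R_p$. For $l\ge1$, the mean of $S_n(x+ly)$ does not change when $x$ is replaced by $x+y'$ with $y'\in R_p$, since this amounts to translating $y$ by $y'/l$. Hence $S(x+y')\approx S(x)$. So the subspace
$$\{(x+y,x)\,|\,x\in V_i,\ y\in R\}$$
of $X_i\oplus-X_i$ is null, and therefore isotropic. Pairing $(y,0)$ with $(x,x)$ shows that $R\perp V_i$, which proves the claim.

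It follows that the mutually orthogonal subspaces $V_{ij}$ span $V_i$. They are thus non-degenerate and their sum is direct. For $x=\sum_jx_j$ with $x_j\in(V_{ij})_p$, the vector $x+\sum_ju_{ij}x_j$ lies in $P_p$, and so
$$S(x)\approx-\sum_jS(u_{ij}x_j)\approx\sum_jS(x_j).$$
Since $X_i$ has no splitting, $V_i=V_{ij}$ for exactly one $j$, and the other $V_{ik}$ vanish. Then $V_{ji}\ne0$, so $V_{ji}=V_j$ for the same reason. The map $u_{ij}$ is the required isomorphism.
\end{proof}

\section{Automorphisms of signature structures}\label{automorphisms}

Let $\alpha$ be a root of $\delta$ and let $\gamma\in\C^*$. Call the pair $(\alpha,\gamma)$ {\em independent} if no positive power of $\gamma$ is an integer power of $\alpha$. The goal of this section is the following.

\begin{theorem}\label{rigidity}
If $u$ is an automorphism of a signature structure, then no pair of joint eigenvalues of $t$ and $u$ is independent.
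\end{theorem}

The idea comes from the study of multiplication by $2$ and by $3$ on the circle, begun by Furstenberg \cite{furstenberg}. There, a sufficiently random measure invariant under one map is spread out towards Haar measure by most powers of the other \cite{jr}. We need this only for some explicit measures, for which we prove it directly.

\subsection{Small measures which spread out}
The measures below are built from homoclinic points, in the sense of \cite{ls}. The counting of digits in the proof is a weak analogue of a theorem of Senge and Straus \cite{ss}. We view the Fourier transform $\hat\lambda$ of a measure on $\T(U)$ as a function on $U^\vee$.

\begin{lemma}\label{noise}
Let $U\subset H_\delta$ and $B\subset U^\vee$ be invariant subspaces. Let $u$ be a linear automorphism of $B$ commuting with $t$, such that all pairs of joint eigenvalues of $t$ and $u$ on $B$ are independent. Then there are measures $\lambda$ on $\T(U)$, arbitrarily close to the point mass at the identity in the weak topology, with the following property. Along some sequence $k\to\infty$,
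$$\hat\lambda(u^kb)\to0\qquad\mbox{for every nonzero }b\in B .$$
\end{lemma}
\begin{proof}
{\em Step 1: The measures.} Write $U^\vee=\bigoplus_i\Q[t^{\pm1}]/(h_i)$ with generators $e_i$, where each $h_i$ is a power of $\delta$. Let $A$ be the $\Z[t^{\pm1}]$-span of the $e_i$. By Gauss' lemma, $A=\bigoplus_i\Z[t^{\pm1}]/(h_i)$. For $b=\sum g_ie_i\in A$, expand
$$g_i/h_i=\sum_{j\in\Z}c_{ij}t^j$$
on the unit circle. Since $\delta$ has no roots there, the real numbers $c_{ij}$ decay exponentially in $|j|$. Modulo $\Z$ they depend only on $b$, and they define homomorphisms $A\to\R/\Z$ which are permuted by $t$. For $0<\theta\le1/2$ put
$$\hat\lambda(b)=\prod_{i,j}\big(1-\theta+\theta\cos2\pi c_{ij}\big)\ \mbox{ for }b\in A,\qquad\hat\lambda(b)=0\ \mbox{ for }b\notin A .$$
This function is positive definite, $t$-invariant and equal to $1$ at $0$. By Bochner's theorem it is the Fourier transform of a measure $\lambda$. Any finite subset of $U^\vee$ lies in $A$ after we divide the $e_i$ by a suitable integer, and $\hat\lambda\to1$ pointwise on $A$ as $\theta\to0$. So $\lambda$ can be made arbitrarily close to the point mass. From now on $A$ and $\theta$ are fixed.

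\vskip1mm
{\em Step 2: A bound in terms of digits.} Let $\ell(b)$ be the least number of terms $\pm t^je_i$ with sum $b$, and put $\ell(b)=\infty$ if $b\notin A$. Let $[c]$ denote an integer nearest to $c$. The integral Laurent polynomial
$$g_i'=g_i-h_i\sum_j[c_{ij}]t^j=h_i\sum_j(c_{ij}-[c_{ij}])t^j$$
is congruent to $g_i$ modulo $h_i$. Taking norms of coefficient sequences, we get
$$\|g_i'\|_1\le\|g_i'\|_2^2\le\|h_i\|_1^2\sum_j(c_{ij}-[c_{ij}])^2 .$$
Also $0\le1-\theta+\theta\cos2\pi c\le\exp(-8\theta(c-[c])^2)$. Hence there is a $\kappa>0$ with
\begin{equation}\label{digits}
0\le\hat\lambda(b)\le e^{-\kappa\ell(b)}\qquad\mbox{for all }b\in U^\vee .
\end{equation}

\vskip1mm
{\em Step 3: Most of the $u^kb$ have many digits.} Fix a nonzero $b\in B$ and a number $C$. We claim that the set of $k\ge1$ with $\ell(u^kb)\le C$ has density zero.

The $\C[t^{\pm1},u^{\pm1}]$-module generated by $b$ has a one-dimensional quotient in which $b$ is nonzero. On this quotient $t$ and $u$ act by an independent pair $(\alpha,\gamma)$. As a $\C[t^{\pm1}]$-module, the quotient embeds in $\C(t)/\C[t]_{(t-\alpha)}$, which is divisible and hence injective. So the quotient map extends to a $\C[t^{\pm1}]$-linear map $\pi$ from $U^\vee\otimes\C$ onto a finite dimensional space $E$ on which $\alpha$ is the only eigenvalue of $t$. With $v=\pi(b)\ne0$ we have
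$$tv=\alpha v,\qquad\pi(u^kb)=\gamma^kv .$$

Let $D\subset E$ be the set of sums of at most $C$ terms $\pm t^j\pi(e_i)$. We show that its closure $\overline D$ lies in the countable set $\pi(A)$. Exchanging $t$ and $t^{-1}$ if necessary, assume $|\alpha|>1$, so that $t^{-j}\to0$ on $E$ as $j\to+\infty$. Let $v_l$ be a convergent sequence in $D$. Pass to a subsequence, merge the terms whose exponents stay a bounded distance apart, and discard the merged terms which vanish. Then either $v_l=0$ for all $l$, or
$$v_l=t^{j_1(l)}d_1+\cdots+t^{j_r(l)}d_r$$
with fixed nonzero $d_s\in\pi(A)$ and with $j_1(l)-j_s(l)\to+\infty$ for $s>1$. We may also assume that $j_1(l)$ is constant or tends to $\pm\infty$. Now $t^{-j_1(l)}v_l\to d_1\ne0$, which rules out $j_1(l)\to+\infty$. So the limit of the $v_l$ is $t^{j_1}d_1$ or $0$, and it lies in $\pi(A)$.

The set $\{z\in\C^*\,|\,zv\in\overline D\}$ is therefore closed, countable and stable under multiplication by $\alpha^{\pm1}$. Its image $Z$ in the compact group $\C^*/\alpha^\Z$ is closed and countable. By independence, $\gamma$ has infinite order in this group. Its powers are thus uniformly distributed in an infinite compact subgroup, whose Haar measure gives $Z$ mass zero. As $Z$ is closed, the $k$ with $\gamma^k\in Z$ have density zero. They include all $k$ with $\ell(u^kb)\le C$, and the claim is proved.

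A finite union of sets of density zero has infinite complement, and $B$ is countable. So there is a sequence $k\to\infty$ along which $\ell(u^kb)\to\infty$ for every nonzero $b\in B$. The lemma follows from \eqref{digits}.
\end{proof}

\subsection{Proof of theorem \ref{rigidity}}
Let $u$ be an automorphism of $X=(V,\lr,t,S)$, and let $M$ and $q$ be as in definition \ref{structure}. The set of independent pairs is stable under Galois conjugation. So the sum of the corresponding joint generalized eigenspaces of $t$ and $u$ is $V'\otimes\C$ for a rational subspace $V'\subset V$. The set is also stable under inverting both entries, so $\lr$ is non-degenerate on $V'$. We must show that $V'=0$.

Put $U=q^{-1}(V')$ and let $B\subset U^\vee$ be the dual of $V'$, on which $t$ and $u$ act by transposition. From now on $S_n$ and $N_n$ are the functions of $M$. Fix a good prime $p$ so large that the relations $\approx$ satisfied by $q$ and $u$ hold at $p$.

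For $k\ge1$ let
$$U^{(k)}=\{(x,x')\in U\oplus U\,|\,qx'=u^kqx\}.$$
There is a constant $C_k$ with $|S_n(x)-S_n(x')|\le C_k$ for all $n$ and all $(x,x')\in U^{(k)}_p$. Since $U^{(k)}_p$ is dense in $\T(U^{(k)})$, property (R2) gives
\begin{equation}\label{closure}
|S_n(\chi)-S_n(\chi')|\le C_k+N_n(\chi)+N_n(\chi')\qquad\mbox{for all }(\chi,\chi')\in\T(U^{(k)}).
\end{equation}

Let $\mu$ be a measure on $\T(U)$. The first projection $\T(U^{(k)})\to\T(U)$ is onto, so $\mu$ has a unique lift which is invariant under translation by the kernel. Let $\mu^{(k)}$ be the image of this lift under the second projection. Integrating \eqref{closure} against the lift, dividing by $n$ and letting $n\to\infty$, we obtain
\begin{equation}\label{compare}
|\bar S(\mu)-\bar S(\mu^{(k)})|\le\bar N(\mu)+\bar N(\mu^{(k)}).
\end{equation}
The kernel of the first projection is $\T(0\oplus\ker q)$, and $B$ is the annihilator of $\ker q$. Hence
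$$\widehat{\mu^{(k)}}(b)=\hat\mu(u^kb)\ \mbox{ for }b\in B,\qquad\widehat{\mu^{(k)}}(b)=0\ \mbox{ for }b\notin B .$$

Now take $x\in U_p$ and let $\mu$ be the convolution $\mu_x*\lambda$, with $\mu_x$ from lemma \ref{averages}(c) and $\lambda$ from lemma \ref{noise}. Since $|\hat\mu|\le|\hat\lambda|$, a subsequence of the $\mu^{(k)}$ converges to the Haar measure $\nu$ of $\T(U)$. By \eqref{compare} and lemma \ref{averages}(a,b),
$$|\bar S(\mu_x*\lambda)-\bar S(\nu)|\le\bar N(\mu_x*\lambda).$$
Let $\lambda$ tend to the point mass at the identity. Then $\mu_x*\lambda\to\mu_x$, and lemma \ref{averages}(a,c) gives
$$\lim_nS_n(x)/n=\bar S(\mu_x)=\bar S(\nu).$$
This holds for every $x\in U_p$, and the case $x=0$ shows that $\bar S(\nu)=0$. By proposition \ref{isotropic}, the form vanishes on $U$ and hence on $V'$. Thus $V'=0$. \qed

\subsection{Proof of theorem \ref{main1}}

\begin{lemma}\label{amphichiral}
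If a signature structure $X$ is isomorphic to $-X$ and $e(X)$ is odd, then $\delta$ is exceptional.
\end{lemma}
\begin{proof}
Let $u:X\to-X$ be an isomorphism. Let $V_+$ and $V_-$ be the generalized eigenspaces of $t$ in $V\otimes\Q(\alpha)$ for $\alpha$ and $\alpha^{-1}$. Each has dimension $e(X)$. Put $w=\det(u|V_+)$. Since $u$ is rational, $\bar w=\det(u|V_-)$. The form puts $V_+$ and $V_-$ in duality and $u$ negates it, so $w\bar w=(-1)^{e(X)}=-1$. By theorem \ref{rigidity} applied to $u^2$, every eigenvalue of $u|V_+$ has a positive power in $\alpha^\Z$. The same is then true of their product $w$.
\end{proof}

Assume that $\delta$ is not exceptional. By the lemma we can choose a function $\sgn$ on isomorphism classes of prime structures such that
\begin{itemize}
\item $\sgn(-X)=-\sgn X$,
\item $\sgn X=\pm1$ if $e(X)$ is odd, and $\sgn X=0$ if $e(X)$ is even.
\end{itemize}
For each knot $K$, fix a structure $X(K)$ and a sequence of reductions and splittings which turns it into a sum of primes $X_1\oplus\cdots\oplus X_r$. Define
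$$\sigma_\delta(K)=\sgn X_1+\cdots+\sgn X_r .$$
A reduction lowers $e$ by an even number. So $\sigma_\delta(K)\equiv e_\delta(K)\pmod2$ and $|\sigma_\delta(K)|\le e_\delta(K)$.

If $K_1\#\cdots\#K_l$ is trivial in $\hC$, then $\bigoplus X(K_j)$ is metabolic by proposition \ref{slice}. A reduction of a summand is a reduction of the sum, so the sum of all the chosen primes is metabolic too. By proposition \ref{pairs},
$$\sigma_\delta(K_1)+\cdots+\sigma_\delta(K_l)=0 .$$
The case $l=2$ shows that $\sigma_\delta$ depends only on the class in $\hC$ and changes sign under inversion. The case $l=3$ then shows that it is additive. Together with section \ref{milnorform}, this proves theorem \ref{main1} for $\hC$ and hence for $\mathcal C$. \qed

\section{Computations}\label{computations}
From now on $\delta$ is an arbitrary symmetric prime. Replacing $w$ by an odd power of itself, we may always assume that the exponent $a$ in \eqref{exc} is a power of two.

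\begin{proof}[Proof of theorem \ref{test}]
If $\delta$ had a root on the unit circle, the involution would be complex conjugation in the corresponding embedding, and $w\bar w$ could not be $-1$. If $i\in\Q(\alpha)$, then $\delta$ is reducible over $\Q(i)$, and so is $\delta(t^2)$.

Assume that $i\notin\Q(\alpha)$. The group $G$ generated by $-1$, $\alpha$ and $w$ contains the infinite cyclic group $\alpha^\Z$ with index a power of two. Its torsion subgroup is thus a $2$-group, hence equal to $\{\pm1\}$. So $G=\pm s^\Z$ for some $s$. The norm $y\mapsto y\bar y$ maps $G$ onto $\{\pm1\}$ and is trivial on $-1$ and on $\alpha$. Therefore $s\bar s=-1$, and $\alpha=\varepsilon s^k$ with $\varepsilon=\pm1$ and $k$ even and nonzero. After replacing $s$ by an odd power, $k\ge2$ is a power of two. Now $\alpha$ is a square in $\Q(\alpha,i)$, so $\delta(t^2)$ is reducible over $\Q(i)$.

We have $\Q(s)=\Q(\alpha)$. The element $s-s^{-1}=s+\bar s$ generates the fixed field of the involution, since $s$ is at most quadratic over it. Let $f\in\Z[z]$ be its primitive minimal polynomial, so that $\deg f=\frac12\deg\delta$. Then
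\begin{equation}\label{product}
\delta(\varepsilon t^k)=\pm\prod_{\eta^k=1}f\big(\eta t-(\eta t)^{-1}\big),
\end{equation}
because both sides are primitive integral Laurent polynomials with the same roots and the same range of exponents. Comparing leading coefficients gives the last assertion.
\end{proof}

\noindent{\bf Example \ref{ex1}.}
Let $4n+1$ be a prime congruent to $13$ mod $16$. There are infinitely many of these, the first with $n=3$. Then $\delta_n$ is irreducible with real roots. Since $n\equiv3\pmod4$ is not a square, $\delta_n$ is not exceptional by theorem \ref{test}. A knot with polynomial $\delta_n$ has algebraic order two \cite{levine2}. Choosing one such knot for each $n$ gives a subgroup $(\Z/2)^\infty$ of $\mathcal C_1$. Every representative of a nonzero element of this subgroup has some $e_{\delta_n}$ odd, so theorem \ref{main1} applies.

\vskip2mm
\noindent{\bf Example \ref{ex2}.}
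Put $y=(t+1)/(t-1)$. For $n,p_1,\dots,p_n$ odd, the Seifert matrix in \cite[section 3.3]{jabuka} shows that the Alexander polynomial of $P(p_1,\dots,p_n)$ is, up to a unit,
$$\frac{(t-1)^{n-1}}{2^ny}\Big(\prod_j(p_j+y)-\prod_j(p_j-y)\Big);$$
see also \cite{belousov}. This is symmetric in the parameters, and inserting a pair $p,-p$ multiplies it by factors of degree at most one. For our two knots we find
\begin{gather*}
344t^2-1406t+2125-1406t^{-1}+344t^{-2},\\
1124t^2-4556t+6865-4556t^{-1}+1124t^{-2}.
\end{gather*}
In terms of $y$, the roots are given by the vanishing of
\begin{align*}
y^4-122y^2+75^2&=(y^2+75)^2-272y^2=(y^2-75)^2+28y^2,\\
y^4-242y^2+135^2&=(y^2+135)^2-512y^2=(y^2-135)^2+28y^2 .
\end{align*}
So both polynomials are irreducible, with fields $\Q(\sqrt{17},\sqrt{-7})$ and $\Q(\sqrt2,\sqrt{-7})$. Neither field contains $i$, and neither $344$ nor $1124$ is a square. By theorems \ref{test} and \ref{main1}, all knots in the example have infinite order.

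The involution is $y\mapsto-y$, with fixed fields $\Q(\sqrt{-119})$ and $\Q(\sqrt{-14})$. In both cases $\Q(\alpha)$ is the genus field of the fixed field and so is unramified over it at every place. Hence $-1$ is a norm locally everywhere, and globally by Hasse's theorem. By remark \ref{order2} the two knots have algebraic order two.

\vskip2mm
\noindent{\bf Example \ref{ex3}.}
By \cite{jabuka}, the polynomial of $P(5,-3,8)$ is the symmetric prime
$$\delta=t^3-2t^2-t+5-t^{-1}-2t^{-2}+t^{-3}.$$
With $z=s-s^{-1}$ one finds $\delta(-s^2)=1-z^2(z^2+4)^2$. Choose $s$ with $s^2=-\alpha$. Then $z^2$ lies in the fixed field of the involution, and so does $z=\pm(z^2+4)^{-1}$. Thus $s=(s^2-1)/z$ lies in $\Q(\alpha)$ and $s\bar s=-1$, so $\delta$ is exceptional. On the other hand $\delta(-1)=1$, so $\delta$ has a negative real root. Hence $\alpha$ is not a square in $\Q(\alpha)$ and $\delta(t^2)$ is irreducible over $\Q$, which excludes \eqref{HK}.

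\section{Proofs of theorems \ref{main2} and \ref{sharp} and of the corollaries}\label{last}

\begin{proof}[Proof of theorem \ref{main2}]
A homomorphism to $\Z$ vanishes on torsion, so the first statement follows from theorem \ref{main1}. The polynomial $\Delta_K$ is the product of its symmetric primes of odd exponent and a factor $h(t)h(t^{-1})$ with $h\in\Z[t^{\pm1}]$. It therefore suffices to factor $\delta(t^k)$ for an exceptional $\delta$ and all large powers of two $k$. For such $k$ we have $w^k=\alpha^b$ with $b\in\Z$.

Write $g^*(t)=\bar g(t^{-1})$. Suppose that an irreducible factor $g$ of $\delta(t^k)$ over $\Q(\zeta_k)$ is a unit multiple of $g^*$. Then the field $\Q(\zeta_k)[t^{\pm1}]/(g)$ has an involution which inverts $\zeta_k$ and $t$. It contains $\Q(\alpha)$ through $\alpha=t^k$, compatibly with the involutions. From $w^k=t^{kb}$ we get $w=\zeta_k^jt^b$ for some $j$. Hence $w\bar w=1$, a contradiction.

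So the irreducible factors of $\delta(t^k)$ come in conjugate pairs, and $\delta(t^k)$ is a unit multiple of some $gg^*$. The unit is a constant, because both polynomials have a symmetric range of exponents. It equals $1$ once we scale $g$ so that $g(1)=1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{sharp}]
Clearly (iii) implies (ii), and (ii) implies (i) by theorem \ref{main2}. For the remaining implication we use a theorem of Boyle and Chen \cite{bc}: for every $f\in\Z[z]$ with $f(0)=1$, the polynomial $\Delta$ defined by \eqref{HK} is the Alexander polynomial of a strongly negative amphichiral knot in $S^3$.

Let $\delta$ be exceptional. In both cases of the theorem $i\notin\Q(\alpha)$, so we have $s$, $\varepsilon$, $k$ and $f$ as in \eqref{product}.

Suppose first that $\varepsilon=1$, as is forced when $\delta$ has a positive real root. Setting $t=1$ in \eqref{product} shows that $f(0)=\pm1$, and we may assume $f(0)=1$. Let $J\subset S^3$ be a negative amphichiral knot which realizes $f$. By \eqref{product},
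$$\prod_{\omega^{k/2}=1}\Delta_J(\omega t)=\pm\delta(t^{k/2}).$$
Since $\delta(1)=1$, the $(k/2)$-fold cyclic branched cover of $J$ is a homology sphere. The lift of $J$ to this cover has Alexander polynomial $\delta$. It is negative amphichiral because the symmetry of $J$ lifts. When $k=2$ this knot is $J$ itself.

It remains to show that $(\varepsilon,k)=(1,2)$ when $\deg\delta\le4$. Otherwise there is a root of unity $\eta\ne\pm1$, of order a power of two, with $\eta^k=\varepsilon$. The algebraic integer $y=\eta-\eta^{-1}$ is nonzero, purely imaginary and not a unit. Setting $t=\eta$ in \eqref{product} shows that $f(y)$ is a unit. So $\zeta=f(-y)/f(y)$ is an algebraic integer all of whose conjugates have modulus one, and $\zeta\equiv1\pmod{2y}$. The algebraic integer $(\zeta-1)/2$ has norm of absolute value at most one and is divisible by $y$, so it is zero.

Thus $f(y)=f(-y)$. As $1\le\deg f\le2$, the polynomial $f$ must be an even quadratic. But then $s^2+s^{-2}$ is rational and $\alpha$ has degree at most two, whereas $\deg\delta=2\deg f=4$. This contradiction completes the proof.
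\end{proof}

\begin{proof}[Proof of corollary \ref{quadratic}]
The discriminant $4n+1$ is a square exactly when $n=m(m+1)$. In that case $\delta_n$ is the polynomial of the ribbon knot $P(2m+1,-2m-1,1)$. Otherwise $\delta_n$ is a symmetric prime, and its field $\Q(\sqrt{4n+1})$ differs from $\Q(i)$. By theorem \ref{sharp} and its proof, $\delta_n$ is then realized by a knot of finite order exactly when it satisfies \eqref{HK}. Since $\delta_n(t^2)=1-n(t-t^{-1})^2$, this means that $n$ is a square.
\end{proof}

\begin{proof}[Proof of corollary \ref{summand}]
Let $K_j$ be the knots, and let $\sigma_j$ be the homomorphism of theorem \ref{main1} for $\delta=\Delta_{K_j}$. The bound $|\sigma_\delta|\le e_\delta$ shows that only finitely many $\sigma_j$ are nonzero on any given knot, and that $\sigma_j(K_l)=0$ for $l\ne j$. Together with the congruence, it gives $\sigma_j(K_j)=\pm1$. So the $\sigma_j$ define a homomorphism $\mathcal C\to\bigoplus_j\Z$ which takes the $K_j$ to a basis.
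\end{proof}

\end{document}
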